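# The sharp range of Simon's conjecture, and counterexamples to the Stanley depth conjectures for ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simon conjectured that every partial shelling of the $d$-skeleton of a simplex on $n$ vertices can be completed. This holds for $d\le2$ and for $n\le d+3$, and was recently disproved for $n=d+13$. We show that it fails already for $n=d+4$, and that for $n\ge 64000$ the known positive cases are the only ones. The construction also gives 2-Leray complexes with arbitrarily large collapsibility number.

A second construction gives a shellable complex whose Stanley–Reisner ideal satisfies $\operatorname{sdepth}I<\operatorname{depth}I$. This disproves Stanley's conjecture for monomial ideals. We then show that this conjecture, and the related conjectures of Herzog and Katthän, fail by arbitrarily large margins.

## 1. Introduction

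### Completing shellings

Let $\Sigma_{d,n}$ be the $d$-skeleton of the simplex on $n$ vertices. Simon [Si] conjectured that $\Sigma_{d,n}$ is *extendably shellable*, meaning that every partial shelling extends to a full one. The following was known.

* The conjecture holds for $d\le2$ (Björner–Eriksson [BE]) and for $n\le d+3$ (Bigdeli–Yazdan Pour–Zaare-Nahandi [BYZ], Dochtermann [D]).
* Coleman, Dochtermann, Geist and Oh [CDGO] proved that shellings of vertex decomposable complexes can be completed. They also proved that every shellable $d$-complex on $d+3$ vertices is vertex decomposable.
* Bolognini and Sentinelli [BS] showed that $\Sigma_{d,d+13}$ is not extendably shellable for $d\ge3$.
* Oh [O] showed that $d-2$ extra vertices always allow a completion, and that some complexes on $8(d-1)$ vertices need that many.

These counterexamples all have $n\ge d+13$, which left nine infinite families $d+4\le n\le d+12$ undecided. We settle all but finitely many cases.

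**Theorem A.** *Let $n\ge 64000$. Then $\Sigma_{d,n}$ is extendably shellable if and only if $d\le 2$ or $d\ge n-3$.*

The positive results for $d+3$ vertices do not even hold approximately with one more vertex.

**Theorem B.** *For every $k\ge1$ there are $d$ and a shellable $d$-complex $\Delta\ne\Sigma_{d,d+4}$ on $d+4$ vertices such that:*

1. *adding between $1$ and $k$ further facets of $\Sigma_{d,d+4}$ to $\Delta$ never gives a Cohen–Macaulay complex;*
2. *no shelling of $\Delta$ extends to a shelling of $\Sigma_{d,d+4+k}$;*
3. *$\Delta$ is not $k$-decomposable.*

Both theorems come from a result about Wegner's notions of $d$-collapsible and $d$-Leray complexes [W]. Every $d$-collapsible complex is $d$-Leray. Matoušek and Tancer [MT] constructed $2d$-Leray complexes that are not $(3d-1)$-collapsible. We show that no function of the Leray number bounds the collapsibility number.

**Theorem C.** *For every $k$ there is a flag $2$-Leray complex in which every face with at most $k$ vertices lies in at least two facets. In particular, it is not $k$-collapsible.*

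### Stanley depth

Completing a shelling of $\Delta$ gives a partition of the nonfaces of $\Delta$ into intervals, hence a Stanley decomposition of the ideal $I_\Delta$ in the polynomial ring $S$. Stanley [St] conjectured that $\operatorname{sdepth}M\ge\operatorname{depth}M$ for every finitely generated multigraded $S$-module $M$. Duval, Goeckner, Klivans and Martin [DGKM] disproved this with a quotient satisfying $\operatorname{sdepth}S/I=\operatorname{depth}S/I-1$. Three conjectures on monomial ideals remained open (see [KY]):

* $\operatorname{sdepth}I\ge\operatorname{depth}I$ (Stanley's conjecture for ideals [St, A]);
* $\operatorname{sdepth}I\ge\operatorname{sdepth}S/I$, often stated with strict inequality (Herzog [H]);
* $\operatorname{sdepth}S/I\ge\operatorname{depth}S/I-1$ (Katthän [Ka]).

**Theorem D.** *Over any field, the following hold.*

1. *There is a shellable $194$-dimensional complex $\Delta$ on $198$ vertices with $\operatorname{sdepth}I_\Delta\le195$ and $\operatorname{depth}I_\Delta=196$.*
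2. *For every $k$, some squarefree monomial ideal has $\operatorname{sdepth}I\le\operatorname{depth}I-k$.*
3. *For every $k$, some squarefree monomial ideal has $\operatorname{sdepth}I\le\operatorname{sdepth}S/I-k$.*
4. *For every $k$, some Cohen–Macaulay Stanley–Reisner ring has $\operatorname{sdepth}S/I\le\operatorname{depth}S/I-k$.*

## 2. Collapsing a simplex

A *complex* $K$ on a finite set $V$ is a family of subsets closed under taking subsets. We write $2^V$ for the full simplex, $K[W]$ for an induced subcomplex, and $K^\vee=\{V\setminus\sigma:\sigma\notin K\}$ for the Alexander dual. For families on disjoint ground sets, the join is $\mathcal A*\mathcal B=\{\sigma\cup\tau:\sigma\in\mathcal A,\ \tau\in\mathcal B\}$.

The interval $[R,G]=\{\sigma:R\subseteq\sigma\subseteq G\}$ has *bottom* $R$ and *top* $G$. A *shelling* of a pure complex is an order of its facets in which the new faces of each facet form an interval.

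A face $R$ is *free* if it lies in exactly one facet $G$; we allow $R=G$. Deleting $[R,G]$ is then a *collapse*, and a *$c$-collapse* if $|R|\le c$. Let $\nu(K)$ be the least size of a free face. A face of a join is free exactly when both of its parts are, so $\nu(K*L)=\nu(K)+\nu(L)$.

A complex is *$c$-collapsible* if $c$-collapses can delete all its faces. It is *$d$-Leray* if $\tilde H_i(K[W])=0$ for all $i\ge d$ and all $W$, with coefficients in a fixed, arbitrary field. The least such $d$ is $\lambda(K)$. We use three standard facts:

* links in a $d$-Leray complex are $d$-Leray;
* $\lambda$ is additive under joins;
* $1$-Leray complexes are clique complexes of chordal graphs.

Call $K$ **$c$-reachable** if it is obtained from $2^V$ by $c$-collapses.

Complementation identifies shellings whose facets have size $|V|-c$ with sequences of collapses that start from $2^V$ and have bottoms of size exactly $c$. The complex reached is the Alexander dual of the complex shelled.

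**Lemma 1.** *Let $K$ be $c$-reachable, with $c\ge 1$. Then its minimal nonfaces have size at most $c$, and $K$ is $(c-1)$-Leray.*

*Proof.* Every nonface contains the bottom of a collapse, which gives the first claim.

A collapse $[R,G]$ deletes from the induced subcomplex on $W$ either nothing or $[R,G\cap W]$. If $R\neq G\cap W$, the homology is unchanged. Otherwise one facet of dimension at most $c-1$ is deleted, and this creates no homology in degrees $\ge c-1$. ∎

**Lemma 2.** *Let $K\neq 2^V$ be nonvoid and $c$-reachable, with $n=|V|>c$. Let $K^+$ be $K$ together with all sets of size less than $c$. Then $\Delta=(K^+)^\vee$ is shellable, and its facets are the complements of the $c$-element nonfaces of $K$. If $\nu(K)>c$, then $\Delta\ne\Sigma_{n-c-1,n}$ and no facet can be appended to a shelling of $\Delta$.*

*Proof.* Consider a collapse $[R,G]$ on the way to $K$. Order $G\setminus R$, and group the members of $[R,G]$ of size at least $c$ by their first $c-|R|$ elements outside $R$. Each group is an interval with a bottom of size $c$, and the groups can be collapsed in lexicographic order. Doing this for every collapse leads from $2^V$ to $K^+$, so $\Delta$ is shellable.

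If $\nu(K)>c$, then $K$ has faces of size $c$, and none of them is free in $K^+$. This gives the last assertion. ∎

**Lemma 3** (see [D] and [CDGO, Lemma 4.1]). *The clique complex of a chordal graph is reachable by collapses whose bottoms have size $2$.*

*Proof.* Order the vertices so that the earlier neighbours of each vertex form a clique. Starting from the complete graph, delete the non-edges $v_jv_i$ with $j<i$ in order of decreasing $i$. When $v_jv_i$ is deleted, the common neighbours of its ends all precede $v_i$, and so are still pairwise adjacent. Hence $v_jv_i$ is free. ∎

Both of our main constructions use the next criterion.

**Lemma 4.** *Let $M$ be a loopless matroid of rank $3$ on $V$, and let $K$ be a complex whose faces have rank at most $2$. Suppose that for every flat $\Phi$ of rank $2$, the complex $K[\Phi]$ is the clique complex of a chordal graph on $\Phi$. Then $K$ is $3$-reachable.*

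*Proof.* We delete the nonfaces in order of decreasing rank.

*Rank 3.* This step is dual to the lexicographic shelling of a matroid [Bj]. Order $V$. The spanning sets whose lexicographically first basis is $B$ form the interval
$$[\,B,\ B\cup\{e: e\in\operatorname{cl}\{b\in B:b<e\}\}\,].$$
Collapse these intervals in lexicographic order of $B$.

*Rank 2.* Fix a flat $\Phi$ of rank $2$. Any remaining set that contains a spanning subset of $\Phi$ lies in $\Phi$, so different flats can be treated independently. Follow the collapses $[R,G]$ from $2^\Phi$ to $K[\Phi]$ given by Lemma 3, but delete only sets of rank $2$.

If $R$ has rank $2$, we delete all of $[R,G]$. Otherwise let $w_1,\dots,w_r$ be the elements of $G\setminus\operatorname{cl}R$, and perform the $3$-collapses
$$[\,R\cup\{w_j\},\ G\setminus\{w_1,\dots,w_{j-1}\}\,],\qquad j=1,\dots,r.$$

*Rank 1.* Every remaining nonface lies in a parallel class. The restriction of $K$ to such a class is the clique complex of a chordal graph, so Lemma 3 finishes the proof. ∎

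## 3. Complexes without small free faces

The following recursion is in the spirit of the Tutte and Zykov constructions of triangle-free graphs with large chromatic number.

Let $L$ be a complex with nonempty vertex set $U$ and facets $F_1,\dots,F_m$. Take a finite $(m+1)$-regular bipartite graph without $4$-cycles, and call one of its sides $P$. By König's theorem its edges split into perfect matchings $M_0,\dots,M_m$.

For $p\in P$, let $\ell_p=\{p_0,p_1,\dots,p_m\}$ be the neighbourhood of the $M_0$-partner of $p$, where $p_i$ is the neighbour along $M_i$. Thus $p_0=p$. We call the sets $\ell_p$ *lines*. They satisfy:

* **(P1)** each map $p\mapsto p_i$ is a permutation of $P$;
* **(P2)** $|\ell_p\cap\ell_q|\le1$ for $p\ne q$.

On $V=P\times U$, put
$$U_p=\{p\}\times U,\qquad \rho_p=\bigcup_{j=1}^m\{p_j\}\times F_j,\qquad G_{p,i}=\rho_p\cup(\{p\}\times F_i).$$
Let $\widehat L$ be the complex generated by the sets $G_{p,i}$, for $p\in P$ and $1\le i\le m$. Thus each fibre $U_p$ carries a copy of $L$, and this copy is joined to a simplex $\rho_p$ made of facets of other copies.

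The set $G_{p,i}$ projects onto $\ell_p$, so the $G_{p,i}$ are pairwise incomparable. Hence $\widehat L$ has $|P||U|$ vertices and $|P|m$ facets.

**Proposition 5.**

1. *$\nu(\widehat L)\ge\nu(L)+1$.*
2. *If $L$ is $3$-reachable, so is $\widehat L$.*
3. *If $L$ is flag and the bipartite graph has no $6$-cycles, then $\widehat L$ is flag.*

*Proof.* (1) Let $\sigma\subseteq G_{p,i}$ be free, and write $\sigma\cap U_p=\{p\}\times\tau$. If $\tau\subseteq F_j$, then $\sigma\subseteq G_{p,j}$. So $\tau$ is free in $L$.

By (P1), $p=q_i$ for some $q\ne p$, and then $\{p\}\times F_i\subseteq\rho_q$. Since $\sigma$ is free, it is therefore not contained in $U_p$. Hence $|\sigma|\ge|\tau|+1$.

(2) Let $N$ be the complex with facets $\rho_p\cup U_p$. By (P2), there is a simple matroid of rank $3$ on $P$ whose rank-$2$ flats are the lines $\ell_p$ and the pairs lying on no line. Replace each point $p$ by the parallel class $U_p$. All faces of $N$ have rank at most $2$ in the resulting matroid.

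By (P2), the restriction of $N$ to $\ell_p\times U$ is the simplex $\rho_p\cup U_p$ with the pairwise disjoint simplices $U_{p_1},\dots,U_{p_m}$ attached along faces. Its restriction to any other rank-$2$ flat consists of two disjoint simplices. Both are clique complexes of chordal graphs, so $N$ is $3$-reachable by Lemma 4.

Now, for each $p$, run through the $3$-collapses $[R,G]$ leading from $2^U$ to $L$, and delete
$$[\,\{p\}\times R,\ \rho_p\cup(\{p\}\times G)\,].$$
Here $R\notin L$, while every facet of $N$ other than $\rho_p\cup U_p$ meets $U_p$ in a copy of a face of $L$. So $\{p\}\times R$ lies in no other facet of $N$. These deletions are therefore $3$-collapses, and those for different $p$ do not interfere. They end at $\widehat L$.

(3) A clique inside one fibre is a face, because $\widehat L[U_p]\cong L$. Any other clique $\sigma$ projects to a set of pairwise collinear points. Since there are no $6$-cycles, these points lie on a single line $\ell_p$. Each vertex of $\sigma$ has a neighbour in $\sigma$ in another fibre, and by (P2) that edge lies in some $G_{p,i}$. So $\sigma\subseteq\rho_p\cup U_p$. As $\sigma\cap U_p$ is a face, so is $\sigma$. ∎

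**Proof of Theorem C.** Start with two isolated vertices and iterate Proposition 5, using regular bipartite graphs of girth at least $8$. These exist in every degree: take bipartite double covers of regular graphs of large girth. We obtain flag $3$-reachable complexes with arbitrarily large $\nu$. They are $2$-Leray by Lemma 1. ∎

**Corollary 6.** *There is a $3$-reachable complex on $63960$ vertices with $\nu\ge4$.*

*Proof.* The boundary of a triangle is $3$-reachable, with three facets and $\nu=2$. Apply the construction with the incidence graph of the projective plane of order $3$. The result has $39$ vertices, $39$ facets and $\nu\ge3$.

Apply it again with the incidence graph of the points $(x,y)\in\mathbb F_{41}^2$ with $x\neq0$ and the lines $y=ax+b$ with $a\ne0$. This graph is $40$-regular, has no $4$-cycles, and has $1640$ vertices on each side. Finally, $39\cdot1640=63960$. ∎

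## 4. Simon's conjecture

### Proof of Theorem A

The positive cases are in [BE, BYZ, D]. Suppose $d\ge3$ and $c=n-d-1\ge3$.

**Case $c\le11$.** Joining with a simplex preserves $\nu$ and $c$-reachability. Joining with two isolated vertices $u,v$ raises $\nu$ by one. It also turns a $c$-reachable complex into a $(c+1)$-reachable one: first collapse $\{u,v\}$, then replace each collapse $[R,G]$ by $[R\cup v,G\cup v]$ followed by $[R,G\cup u]$.

So Corollary 6 gives a $c$-reachable complex with $\nu>c$ on any number $n\ge63960+2(c-3)$ of vertices. Lemma 2 applies.

**Case $c\ge12$.** Here we repeat the argument of [BS] with vertex classes of arbitrary size. If $\Sigma_{d,n}$ is not extendably shellable, neither is $\Sigma_{d+1,n+1}$: cone the partial shelling, and note that a completion would restrict to the link of the apex. So we may assume $d=3$ and $n\ge16$.

By [BS, §4] there is a shellable contractible $2$-complex $\Gamma$ on $[8]$, with complete $1$-skeleton, in which any four vertices span at most two triangles. Choose $f:[n]\to[8]$ with all fibres of size at least $2$, and let
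$$E=\{\sigma:|\sigma|\le4,\ f(\sigma)\in\Gamma\}.$$

Let $[R,F]$ be an interval of a shelling of $\Gamma$. Contractibility gives $|R|\le2$. Group the sets $\sigma\subseteq[n]$ with $f(\sigma)\in[R,F]$ by their least elements in the fibres over $R$. The groups are intervals $[R',G']$ with $|R'|=|R|$ and
$$|G'|\ge|R|+2(3-|R|)\ge4.$$
Follow the shelling of $\Gamma$. At each step take the groups in decreasing lexicographic order of their least elements, and within a group take the $4$-sets in lexicographic order. Subsets of $G'$ that do not contain $R'$ belong to earlier groups, and lexicographic order shells each skeleton of the simplex on $G'\setminus R'$. So this order shells $E$.

Every $4$-set outside $E$ contains at least two triples that $f$ maps onto missing triangles of $\Gamma$. These triples are minimal nonfaces of $E$, so the new faces of the $4$-set do not form an interval. The shelling cannot be continued. ∎

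### Proof of Theorem B

Take a $3$-reachable complex $K$ from Section 3 with vertex set $V$ and $\nu(K)\ge3k+3$. Let $\Delta=(K^+)^\vee$, as in Lemma 2 with $c=3$.

**(1)** Add to $\Delta$ the facets $V\setminus T$ for $T\in\mathcal T$, where $\mathcal T$ is a set of between $1$ and $k$ triangles of $K$. Let $Z=\bigcup\mathcal T$, and let $\sigma$ be a facet of $K[Z]$ containing some $T\in\mathcal T$.

Since $|\sigma|\le3k$, the face $\sigma$ is not free, so its link in $K$ is not a simplex. Choose a minimal nonface $N$ of this link consisting of vertices of the link. Then $|N|\ge2$, and $N\cap Z=\emptyset$ by maximality of $\sigma$. Every nonface of $K$ inside $\sigma\cup N$ contains $N$. By Lemma 1, one such nonface is a triple $T'$.

In a Cohen–Macaulay complex, any two facets are joined by a chain of facets that contain their intersection, with consecutive facets differing in one vertex. Here that would give a chain of triples from $T$ to $T'$ inside $\sigma\cup N$. Each triple would be in $\mathcal T$ or be a nonface of $K$, and consecutive triples would share two elements. But triples of the first kind miss $N$, and those of the second kind contain $N$. So no such chain exists.

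**(2)** Suppose there is a completion using $k$ extra vertices. Intersect its intervals with $2^V$. The first nonempty intersection after the shelling of $\Delta$ is an interval whose top has size between $|V|-3-k$ and $|V|-3$. Taking complements in $V$ gives a free face of $K^+$ of size between $3$ and $k+3$. This face is also free in $K$, a contradiction.

**(3)** By (1), $\Delta$ is not a simplex. If it is $k$-decomposable, it has a nonempty face $A$ with $|A|\le k+1$ whose deletion is a shellable $d$-complex. The Alexander dual of that deletion is
$$K'=K^+\cup2^{V\setminus A}.$$
It is $3$-reachable, hence $2$-Leray.

We claim that $(\operatorname{lk}_{K'}\sigma)[V\setminus A]$ is $1$-Leray for every face $\sigma\subseteq A$ of $K'$. For $\sigma=\emptyset$ it is a simplex. For $s\in\sigma$ and $W\subseteq V\setminus A$, put $X=\operatorname{lk}_{K'}(\sigma\setminus s)$ and consider the exact sequence
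$$\tilde H_{i+1}(X[W\cup s])\to\tilde H_i((\operatorname{lk}_{K'}\sigma)[W])\to\tilde H_i(X[W]).$$
For $i\ge1$, the left term vanishes because $X$ is $2$-Leray, and the right term vanishes by induction. This proves the claim.

Let $\sigma$ be a facet of $K[A]$; it is nonempty. Then $\operatorname{lk}_K\sigma$ is an induced subcomplex of $(\operatorname{lk}_{K'}\sigma)[V\setminus A]$, so it is the clique complex of a chordal graph. A nonempty chordal graph has a simplicial vertex, so this link has a free face of size at most $1$. Hence $\nu(K)\le k+2$, a contradiction. ∎

## 5. Stanley depth

For a family $\mathcal Q$ of sets, let $\pi(\mathcal Q)$ be the least $c$ such that $\mathcal Q$ has a partition into intervals with bottoms of size at most $c$. Joins of intervals are intervals, so $\pi(\mathcal A*\mathcal B)\le\pi(\mathcal A)+\pi(\mathcal B)$.

We use the theorem of Herzog, Vladoiu and Zheng [HVZ]. Let $I$ be a squarefree monomial ideal and let $M$ be $I$ or $S/I$. Then $\operatorname{sdepth}M$ is the largest $s$ such that the supports of the squarefree monomials of $M$ can be partitioned into intervals with tops of size at least $s$.

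For a nonvoid complex $K\ne2^V$ with $|V|=n$, let $J_K=I_{K^\vee}$. The supports of its squarefree monomials are the complements of the faces of $K$. Therefore
$$\operatorname{sdepth}J_K=n-\pi(K),\qquad \operatorname{sdepth}S/J_K=n-\pi(2^V\setminus K),\qquad \operatorname{depth}J_K=n-\lambda(K).\tag{1}$$
The last equality follows from the formulas of Hochster and Terai [MS, Chapter 5].

### 5.1 Lifting a complex

In [DGKM], many copies of a non-partitionable relative complex are glued along an *induced* subcomplex, and the pigeonhole principle is applied. The following device permits similar counting when the shared faces do not form an induced subcomplex.

Let $T$ be a finite set of *types*. Give each type $t$ an *index set* $\iota(t)\subseteq[r]$, and put $\iota(\tau)=\bigcup_{t\in\tau}\iota(t)$ for $\tau\subseteq T$. For $\omega\in[q]^r$, define the *lift*
$$\tau^\omega=\{(t,\omega|_{\iota(t)}):t\in\tau\}.$$
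For $\mathcal Q\subseteq 2^T$, let $\mathcal Q(q)$ be the family of all lifts of its members. It is a complex if $\mathcal Q$ is. Call $\tau$ *full* if $\iota(\tau)=[r]$, and call $[R,G]$ *level* if $\iota(R)=\iota(G)$. The following facts are immediate.

* The set $\tau$ has exactly $q^{|\iota(\tau)|}$ lifts.
* A lift of a full set lies in exactly one *block* $T^\omega$.
* A level interval lifts to a disjoint union of intervals, with bottoms of the same size.

### 5.2 Proof of Theorem D(1)

We write sets as words. Take $r=3$, $T=\{a,a',b,b',x,y\}$ and
$$\iota(a)=\iota(a')=1,\qquad\iota(b)=\iota(b')=2,\qquad\iota(x)=23,\qquad\iota(y)=13.$$
Let $X$ be the complex on $T$ with minimal nonfaces
$$abx,\quad aby,\quad ab'y,\quad a'bx.$$
Up to relabelling, the full faces of $X$ are the complements of the faces of the six-vertex relative complex in [DGKM, Remark 3.6].

**The complex $X(q)$ is $3$-reachable for $q\ge2$.** Let $A_i$ be the set of vertices of types $a,a',y$ with $\omega_1=i$. Let $B_j$ be the set of vertices of types $b,b',x$ with $\omega_2=j$. Take the rank-$3$ matroid with these $2q$ parallel classes in general position.

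Each block lies in some $A_i\cup B_j$. The restriction of $2^T(q)$ to $A_i\cup B_j$ is the join of a tetrahedron with $q$ disjoint edges. Its restriction to $A_i\cup A_{i'}$ or $B_j\cup B_{j'}$ consists of two disjoint copies of the join of an edge with $q$ points. These are clique complexes of chordal graphs, so $2^T(q)$ is $3$-reachable by Lemma 4.

The four collapses
$$[abx,\,T],\qquad[aby,\,T\setminus x],\qquad[ab'y,\,T\setminus b],\qquad[a'bx,\,T\setminus a]$$
lead from $2^T$ to $X$. Their bottoms are full, so they can be performed independently in every block. This leads to $X(q)$.

**The obstruction.** Consider the four full faces
$$\mathcal F=\{ab'x,\ axy,\ bxy,\ a'by\}.$$
The union of the first two contains $ab'y$. The union of the last two contains $a'bx$. The union of any other two contains $abx$. So no two of their $4q^3$ lifts lie in a common face of $X(q)^+$. In any interval partition of $X(q)^+$, these lifts therefore lie in different intervals, which have different bottoms.

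The proper subsets of members of $\mathcal F$ are as follows.

| Sets | Lifts of each |
|---|---|
| $ax,\ xy,\ by$ | $q^3$ |
| $ab',\ b'x,\ ay,\ bx,\ a'b,\ a'y,\ x,\ y$ | $q^2$ |
| $a,\ a',\ b,\ b'$ | $q$ |
| $\emptyset$ | $1$ |

So only $3q^3+8q^2+4q+1$ bottoms of size at most $2$ are available. For $q=9$ this number is $2872$, while $4q^3=2916$. Hence $\pi(X(9)^+)\ge3$.

There are $4q+2q^2=198$ vertices. By Lemma 2, $\Delta=(X(9)^+)^\vee$ is shellable of dimension $194$. Thus $\operatorname{depth}S/I_\Delta=195$ and $\operatorname{depth}I_\Delta=196$. By (1), $\operatorname{sdepth}I_\Delta\le195$. ∎

### 5.3 Proof of Theorem D(2)

**Lemma 7.** *Suppose a complex $Y$ on a set of types has four full faces of size $e+1$, no two in a common face. Suppose that among all their proper subsets exactly three are full, and that these have size $e$. Let $\varepsilon=\log_8(16/15)$. If $q$ is large enough, then*
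$$\pi\big(Y(q)^{*t}\big)\ge(e+\varepsilon)t\qquad\text{for all }t\ge1.$$

*Proof.* Put $N=q^r$ and $u=1/8$. Let $f=\sum u^{|R|}$, summed over all sets $R$ contained in a lift of one of the four faces. For large $q$,
$$f=N\big(4u^{e+1}+3u^e+O(1/q)\big)\le\tfrac{15}{4}Nu^e.$$
Choosing one of the $4N$ lifts in each factor gives $(4N)^t$ faces of the join, no two in a common face. In an interval partition, their intervals have distinct bottoms. If all bottoms have size at most $p$, then $(4N)^tu^p\le f^t$. This gives $8^{p-et}\ge(16/15)^t$. ∎

Apply the lemma to $X$ and $\mathcal F$, with $e=2$. For $K=X(q)^{*t}$ we get $\pi(K)\ge(2+\varepsilon)t$. By Lemma 1, $\lambda(K)\le2t$. So (1) gives
$$\operatorname{depth}J_K-\operatorname{sdepth}J_K\ge\varepsilon t.\qquad∎$$

### 5.4 Proof of Theorem D(3)

**Lemma 8.** *There are complexes $K\subset K'$ with $\pi(K')\le3$, $\pi(K'\setminus K)\le3$, and $\pi(K^{*t})\ge(3+\varepsilon)t$ for all $t$.*

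*Proof.* Add a seventh type $z$, take $r=6$, and put
$$\iota(a)=\iota(a')=15,\quad\iota(b)=24,\quad\iota(b')=2,\quad\iota(x)=236,\quad\iota(y)=13,\quad\iota(z)=456.$$
Let $Y'$ have minimal nonfaces $ab$ and $ab'y$. Its facets are $a'bb'xyz$, $aa'b'xz$ and $aa'xyz$. Let $Y$ be obtained from $Y'$ by deleting the interval $[a'bx,\ a'bb'xyz]$.

Put $K=Y(q)$ and $K'=Y'(q)$, with $q$ large. Since $a'bx$ is full, the deleted interval is level. Hence $\pi(K'\setminus K)\le3$.

The four sets $\sigma\cup z$ with $\sigma\in\mathcal F$ are full faces of $Y$, and no two lie in a common face. The members of $\mathcal F$ themselves are no longer full: in the order listed, they miss the indices $4,4,5,6$. So the only full proper subsets of the four faces are $axz$, $xyz$ and $byz$. Lemma 7 applies with $e=3$.

It remains to partition $Y'$ into level intervals with bottoms of size at most $3$. The faces of size at least $4$ that avoid $z$ are covered by
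$$\begin{gathered}
[a'bx,\,a'bb'xy],\quad[bxy,\,bb'xy],\quad[a'xy,\,a'b'xy],\\
[a'by,\,a'bb'y],\quad[ab'x,\,aa'b'x],\quad[axy,\,aa'xy].
\end{gathered}$$
Those that contain $z$ are covered by adjoining $z$ to the bottom and top of each of
$$\begin{gathered}
[b'y,\,a'bb'xy],\quad[by,\,a'bxy],\quad[xy,\,aa'xy],\quad[ax,\,aa'b'x],\quad[a'x,\,a'bb'x],\\
[ay,\,aa'y],\quad[bx,\,bb'x],\quad[ab',\,aa'b'],\quad[a'b,\,a'bb'].
\end{gathered}$$
The resulting fifteen intervals are level and pairwise disjoint. Take every remaining face as a one-element interval. Lifting this partition gives $\pi(K')\le3$. ∎

Let $V$ be the ground set of these complexes. Put $D=K'\setminus K$ and $p_t=\pi(K^{*t})$, with $p_0=0$. The sequence $p_t$ is subadditive, so $p_t/t$ tends to a limit $\theta$. By Lemma 8, $\theta>3$.

We partition the nonfaces of $K^{*t}$ in two parts.

First consider the nonfaces of $K'^{*t}$. They form the disjoint union of the families
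$$K'^{*(j-1)}*(2^V\setminus K')*(2^V)^{*(t-j)},\qquad 1\le j\le t.$$
Each of these has $\pi\le3t+|V|$.

Next consider $K'^{*t}\setminus K^{*t}$. For a member of this family, the set of coordinates lying in $D$ is a nonempty subset of $[t]$. Biró, Howard, Keller, Trotter and Young [BHKTY] proved that the nonempty subsets of $[t]$ can be partitioned into intervals $[R,G]$ with $|G|\ge t/2$. The members belonging to $[R,G]$ form a join with factors

* $D$ at the coordinates in $R$;
* $K'$ at the coordinates in $G\setminus R$;
* $K$ at the coordinates outside $G$.

Consequently
$$\pi(K'^{*t}\setminus K^{*t})\le\max_{0\le s\le t/2}\big(3(t-s)+p_s\big)\le\frac{3+\theta}{2}\,t+o(t).$$
By (1), the ideal $J=J_{K^{*t}}$ satisfies
$$\operatorname{sdepth}S/J-\operatorname{sdepth}J\ge\frac{\theta-3}{2}\,t-o(t).$$
The right side tends to infinity. ∎

### 5.5 Proof of Theorem D(4)

We show that the argument of [DGKM] also excludes fractional partitions, and that this stronger obstruction accumulates under joins.

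Consider the complex with facets
$$1249,\ 1269,\ 1569,\ 1589,\ 1489,\ 1458,\ 1457,\ 4578,\ 1256,\ 0125,\ 0256,\ 0123,\ 1234,\ 1347.$$
Let $C$ consist of three copies of it, glued along the induced subcomplex on $\{0,2,3,4,6,7,8\}$. By [DGKM, Theorem 3.5], $C$ is Cohen–Macaulay of dimension $3$. So the Stanley–Reisner ring of $C^{*t}$ is Cohen–Macaulay of depth $4t$.

A *fractional partition* of $C$ assigns nonnegative weights to the intervals of $C$ so that the intervals containing any given face have total weight $1$.

**Claim.** *No fractional partition of $C$ uses only intervals whose tops are facets.*

Suppose one does. Let $w(\sigma,F)$ be the total weight of the intervals with top $F$ that contain $\sigma$. Then $\sum_Fw(\sigma,F)=1$, and in particular $w(F,F)=1$. For $\sigma,\tau\subseteq F$ it follows that
$$w(\sigma,F)+w(\tau,F)\le1+w(\sigma\cap\tau,F).\tag{2}$$

Work in one of the three copies. The triangle $489$ lies only in $1489$, so (2) gives $w(148,1489)\le w(48,1489)$. The triangle $148$ lies only in $1489$ and $1458$. Using (2) again,
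$$\begin{aligned}w(45,1458)\le w(458,1458)&\le1-w(148,1458)+w(48,1458)\\&\le w(48,1489)+w(48,1458).\end{aligned}$$
The triangles $157$ and $578$ lie only in $1457$ and $4578$, respectively. So (2) gives $w(5,F)\ge w(45,F)$ for these two facets $F$. The edge $45$ lies only in $1458$, $1457$ and $4578$. Hence
$$w(5,1457)+w(5,4578)\ge1-w(48,1489)-w(48,1458).$$
The automorphism $(0\,7)(2\,4)(6\,8)$ gives likewise
$$w(5,0125)+w(5,0256)\ge1-w(26,1269)-w(26,1256).$$
The two left sides sum to at most $1$. So the facets of each copy use total weight at least $1$ on the shared edges $48$ and $26$. There are three copies, and these two edges have total weight $2$. This proves the claim.

By compactness, there is $\delta>0$ such that every fractional partition gives total weight at least $\delta$ to the intervals whose tops are not facets.

Now take any interval partition of $C^{*t}$. Each of its intervals is a join of $t$ intervals of $C$. Choose a face $\sigma=(\sigma_1,\dots,\sigma_t)$ and an index $j\in[t]$ independently and uniformly at random. Let $\mathbf I$ be the $j$-th factor of the interval containing $\sigma$.

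The face $\sigma_j$ is uniform in $C$. Conditioned on $\mathbf I$, it is uniform in $\mathbf I$. Writing $|C|$ for the number of faces, we conclude that
$$I\mapsto\frac{|C|}{|I|}\Pr(\mathbf I=I)$$
is a fractional partition of $C$. So the top of $\mathbf I$ fails to be a facet with probability at least $\delta/|C|$.

Some interval of the partition therefore has at least $\delta t/|C|$ such factors, and its top has size at most $4t-\delta t/|C|$. By [HVZ], the depth exceeds the Stanley depth by at least $\delta t/|C|$. ∎

## 6. Remaining questions

Extendable shellability of $\Sigma_{d,n}$ is left undecided for finitely many pairs, all with $d\geq 3$, $d+4\le n\le d+12$ and $n<64000$. We have not tried to optimize this constant.

We also do not know whether every partial shelling of $\Sigma_{d,n}$ extends to a *partitioning* of $\Sigma_{d,n}$. A negative answer would require a counterexample to Herzog's weak inequality in which the complex is shellable, which our proof of Theorem D(3) does not provide.
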